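\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\occ}{occ}
\DeclareMathOperator{\tr}{tr}

\title[Multiplicities, rank and covering number]{Spectral multiplicities, rank and covering number of mixing transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

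\begin{abstract}
It is shown that a non-empty set $E\subset\N\cup\{\infty\}$ and numbers $r$, $b$ are the set of spectral multiplicities, the rank and the covering number of an ergodic transformation if and only if $1/r\le b\le 1/\sup E$, and $b<1$ when $r>1$. Every such triple is realized by a \emph{mixing} transformation with minimal self-joinings of all orders and Lebesgue maximal spectral type.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

By a transformation we mean an invertible measure preserving map $T$ of a non-atomic standard probability space $(X,\mu)$. We write $\M(T)\subset\N\cup\{\infty\}$ for the essential range of the multiplicity function of the Koopman operator $U_Tf=f\circ T$ on $L^2(X,\mu)\ominus\C$. Two combinatorial invariants restrict this set. The \emph{rank} $\rk T$ is the number of Rokhlin towers needed to approximate $T$. The \emph{covering number}, or local rank, $\beta(T)$ is the largest part of the space that one approximating tower can occupy. For ergodic $T$ we have, with $1/\infty=0$,
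$$
\frac1{\rk T}\le\beta(T)\le\frac1{\sup\M(T)}
$$
(see \cite{Ch}, \cite{Ki}, \cite{Fe} and Section~1). We consider three questions.
\begin{itemize}
\item[\bf(Pr1)] Which sets are of the form $\M(T)$ with $T$ mixing?
\item[\bf(Pr2)] Which triples are of the form $(\M(T),\rk T,\beta(T))$ with $T$ ergodic, and which with $T$ mixing?
\item[\bf(Pr3)] Can they be realized by transformations without factors or symmetries?
\end{itemize}

Danilenko \cite{Da1} showed that every subset of $\N$ containing $1$ or $2$ has a mixing realization. Other answers to (Pr1) include the sets $\{2,\dots,n\}$ (Ageev \cite{Ag}), the singletons $\{n\}$ (Tikhonov \cite{Ti}) and the sets containing $\infty$ (Ryzhikov \cite{Ry2}); see also the survey \cite{Da2}. Question (Pr2) goes back to Mentzen \cite{Me}, who found transformations with simple spectrum and any finite rank. Kwiatkowski and Lacroix \cite{KL} realized all pairs $(\sup\M(T),\rk T)=(m,r)$ with $2\le m\le r<\infty$. Filipowicz and Kwiatkowski \cite{FK} prescribed the rank and the covering number in the case of simple spectrum. These results do not provide mixing realizations. As for (Pr3), the multiplicities in \cite{Ag}, \cite{Da1}, \cite{Ti} come from group extensions, Cartesian products or auxiliary group actions. We also mention the recent construction \cite{OA2} of a diffeomorphism with simple Lebesgue spectrum.

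The following theorem answers all three questions.

\begin{main}
Let $\emptyset\ne E\subset\N\cup\{\infty\}$, $r\in\N\cup\{\infty\}$ and $0\le b\le1$. The following are equivalent.
\begin{enumerate}
\item[(i)] There is an ergodic $T$ with $\M(T)=E$, $\rk T=r$ and $\beta(T)=b$.
\item[(ii)] $1/r\le b\le1/\sup E$, and $b<1$ if $r>1$.
\item[(iii)] There is $T$ as in \textup{(i)} which is mixing of all orders and has minimal self-joinings of all orders.
\end{enumerate}
Moreover, in \textup{(iii)} the maximal spectral type can be taken Lebesgue, and the multiplicity function can be any even measurable function on $\R/\Z$ with essential range $E$.
\end{main}

Thus the hypothesis on $E$ in \cite{Da1} can be dropped, and $E$ has a mixing realization of \emph{every} rank $r\ge\sup E$. These realizations have no non-trivial factors and commute only with their powers. For $E=\{m\}$ we get Lebesgue spectrum of multiplicity $m$ in every rank $r\ge m$.

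The proof uses several ideas from earlier work:
\begin{itemize}
\item random spacers \cite{Or}, and the study of joinings through overlaps of long blocks \cite{Ru}, \cite{Ki};
\item the Frankl--R\"odl--Pippenger theorem on matchings, in the form due to Kahn \cite{Ka};
\item sampling a function on a torus along quadratic phases, after splitting its Fourier coefficients, and packing the resulting frequency arcs by a matching. To our knowledge this scheme originates in the work \cite{OA1} on flat $\pm1$ polynomials. We need a vector-valued version with prescribed local statistics, which we prove in full.
\end{itemize}

The paper is organized as follows. Section~1 contains the definitions and the implication (i)$\Rightarrow$(ii). Section~2 describes the Markov chains which approximate $T$. In Section~3 we imitate such a chain by rotations of tori. In Section~4 we use the rotations to build long words which locally look like the chain, are far from each other, and have Fourier transforms prescribed up to phases. In Section~5 these words become the towers of $T$. Their Fourier transforms are the columns of a matrix whose rank at each frequency is the desired multiplicity. In Section~6 we compute the self-joinings, the rank and the covering number of $T$. Section~7 contains concluding remarks.

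\section{Towers and self-joinings}

A \emph{tower} with base $B$ and height $\ell$ is a union $Y=\bigsqcup_{0\le t<\ell}T^tB$ of disjoint \emph{levels}. A sequence of towers $Y_k$ with bases $B_k$ and heights $\ell_k$ is \emph{fine} if
$$
\sum_{0\le t<\ell_k}\min\{\mu(T^tB_k\cap C),\ \mu(T^tB_k\setminus C)\}\to0
$$
for every measurable $C$. In other words, $C\cap Y_k$ is approximated by unions of levels. Since $\mu$ is non-atomic, this forces $\mu(B_k)\to0$. The covering number $\beta(T)$ is the supremum of $\limsup\mu(Y_k)$ over all fine sequences. The rank is the least $r$ for which there are $r$ fine sequences whose $k$-th terms are disjoint and have total measure tending to $1$. If there is no such $r$, the rank is $\infty$.

The implication (i)$\Rightarrow$(ii) is known; we recall the argument. Clearly $\beta(T)\ge1/\rk T$, and $\beta(T)=1$ gives $\rk T=1$ by a diagonal argument. Let $(Y_k)$ be fine with $\mu(Y_k)\to b'>0$. Then $\ell_k\to\infty$, so $1_{Y_k}\to b'$ weakly by ergodicity. Hence the projection $P_k$ onto the cyclic space of $1_{B_k}$ satisfies $\liminf\|P_kg\|^2\ge b'\|g\|^2$ for every $g$. If $m\le\sup\M(T)$, there are unit vectors $g_1,\dots,g_m$ with orthogonal cyclic spaces and the same spectral measure. In each fiber of the spectral decomposition $P_k$ has rank at most one, so $\sum_i\|P_kg_i\|^2\le1$. Thus $mb'\le1$.

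Since (iii)$\Rightarrow$(i) is trivial, it remains to prove (ii)$\Rightarrow$(iii) together with the last assertion of Main Theorem.

An \emph{off-diagonal} is the image of $\mu$ under a map $x\mapsto(T^{t_1}x,\dots,T^{t_k}x)$. We say that $T$ has \emph{minimal self-joinings of all orders} if every ergodic self-joining of any order is a product of off-diagonals \cite{Ru}, \cite{dJR}. For this it suffices that
\begin{itemize}
\item[(J1)] every ergodic 2-fold self-joining is $\mu\times\mu$ or an off-diagonal;
\item[(J2)] every pairwise independent self-joining is the product measure.
\end{itemize}
If $T$ is mixing, every limit of off-diagonals with $|t_i-t_j|\to\infty$ for $i\ne j$ is pairwise independent. So mixing and (J2) imply mixing of all orders.

\section{Block chains}

We put $\T=\R/\Z$ and $e(\theta)=e^{2\pi i\theta}$. Vectors are columns, and $|\cdot|$ is the Euclidean or Hilbert--Schmidt norm. Distances between distributions on finite sets are taken in total variation. The Koopman operator of the shift under consideration is denoted by $U$. A vector function $f$ has \emph{spectral density} $\Phi$ if $\int (U^tf)f^*=\int_\T e(t\theta)\Phi(\theta)\,d\theta$ for all $t$. For a matrix function $G$ on $\T$, the vector $G(U)f$ then has density $G\Phi G^*$. Our vector and matrix functions of $\theta$ satisfy $G(-\theta)=\overline{G(\theta)}$, so it is enough to define them on $(0,1/2)$.

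Let $p=(p_1,\dots,p_r)$ be a probability vector with positive entries, $h\in\N$ and $s>1$. Put
$$
A=(\{1,\dots,r\}\times\{0,\dots,h-1\})\cup\{*\}.
$$
The word $(i,0)(i,1)\dots(i,h-1)$ is the $i$-th \emph{block}, and $*$ is the \emph{spacer}. The \emph{block chain} $\nu$ with parameters $(p,h,s)$ is the following stationary Markov measure on $A^\Z$. A block, once started, is completed and followed by $*$. The letter $*$ is followed by $(i,0)$ with probability $p_i/s$, and by $*$ otherwise. This chain is irreducible and aperiodic, and
$$
\nu(i,t)=\frac{p_i}{h+s},\qquad \nu(*)=\frac s{h+s}.
$$
A finite word is \emph{legal} if it is a concatenation of blocks and spacers in which every block is followed by a spacer.

Define $f:A\to\R^A$ by $f(a)=(1_{\{a=a'\}}-\nu(a'))_{a'\in A}$, so that $|f|^2\le2$. We regard functions on $A$ as functions of the zero coordinate. The spectral density $\Phi$ of $f$ is continuous. For a word $w$ of length $N$ put
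$$
\widehat w(\theta)=N^{-1/2}\sum_{0\le t<N}f(w(t))e(-t\theta)\in\C^A.
$$

Let $\sigma_i=\nu(i,0)^{-1/2}(1_{(i,0)}-\nu(i,0))$. The vectors $\sigma=(\sigma_i)_{i\le r}$ and $f$ generate the same closed invariant subspace $H(\nu)\subset L^2(\nu)$. The starting times of blocks form a renewal process, and the numbers of the blocks are independent of it and of each other. Hence $\sigma$ has spectral density
\begin{equation}\label{Sigma}
\Sigma(\theta)=I+2\operatorname{Re}\frac{\psi(\theta)}{1-\psi(\theta)}\,\big(\sqrt{p_ip_j}\big)_{i,j},
\qquad \psi(\theta)=\frac{e((h+1)\theta)}{s-(s-1)e(\theta)}.
\end{equation}
For $\theta\ne0$ we have $|\psi|<1$, so $\Sigma$ is positive definite. As $s\to\infty$, $\Sigma\to I$ uniformly in $h$ and in $\theta$ outside any neighborhood of $0$.

A real vector function $\phi=(\phi_1,\dots,\phi_r)$ is a \emph{white generator} if $\{U^t\phi_i\}$ is an orthonormal basis of $H(\nu)$. An example is $\Sigma^{-1/2}(U)\sigma$. For any white generator we have $f=K(U)\phi$, where $KK^*=\Phi$.

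A \emph{coloring} is a map $\chi$ from $A$ to a finite set whose fibers have $\nu$-measure at most $1/10$. A word of length $\ell$ \emph{resembles} a word $u$ of $\ell$ colors if its $\chi$-image agrees with $u$ in at least $3\ell/4$ places. Let $\nu\langle u\rangle$ be the probability of this event. The number of agreements has mean at most $\ell/10$. Since the chain mixes exponentially, its fourth central moment is $O(\ell^2)$, uniformly in $u$. Therefore
\begin{equation}\label{ball}
\ell\max_{|u|=\ell}\nu\langle u\rangle\to0\quad\text{as }\ell\to\infty.
\end{equation}

We now describe the Fourier transforms that we will be able to prescribe. Let $(\Omega,\Prob)$ be a standard probability space. Let $\gamma_\theta$ be a circularly symmetric complex Gaussian vector with covariance $\Phi(\theta)$. A measurable map $Z:\T\times\Omega\to\C^A$ with $Z(-\theta,\omega)=\overline{Z(\theta,\omega)}$ is \emph{admissible} if, for a.e.\ $\theta$,
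\begin{equation}\label{adm}
\E\,\varphi(Z(\theta,\cdot))=\E\,\varphi(\gamma_\theta)
\end{equation}
for all Borel $\varphi\ge0$ such that $\varphi(cz)=|c|^2\varphi(z)$, $c\in\C$. In particular, $\E ZZ^*=\Phi$. We compare vectors modulo phases, using
$$
\dist(z,z')=\min_{|c|=1}|z-cz'|.
$$

\section{Quasi-periodic models}

In this section and the next, a block chain $\nu$ is fixed. We use three classical estimates for exponential sums \cite[Ch.~V, \S4]{Zy}. Let $g$ be a real function with monotone derivative on an interval $J$.
\begin{itemize}
\item[(E1)] If $|g'|\le c<1$, then $\sum_{t\in J}e(g(t))=\int_Je(g)+O_c(1)$.
\item[(E2)] If $g'$ stays at distance at least $\varrho$ from $\Z$, the sum is $O(1/\varrho)$.
\item[(E3)] If $g''=c/N$ with $c\ne0$, and $|J|\le N$, the sum is $O_c(\sqrt N)$.
\end{itemize}

\begin{lemma}\label{chirp}
\textup{(i)} As $|c|\to\infty$, the sequence of moduli of the Fourier coefficients of $e(cy^2/2)$, $0\le y<1$, is within $o(1)$ in $\ell^2(\Z)$ of $|c|^{-1/2}$ times the indicator of the interval between $0$ and $c$.

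\textup{(ii)} Let $\tau>0$ and $0<|c|\tau<1$. Let $J_N$ be an interval of length $\tau N+O(1)$ with center $t_N$. Then
$$
\Big|N^{-1/2}\sum_{t\in J_N}e\Big(\frac{c(t-t_N)^2}{2N}-t\theta\Big)\Big|\to|c|^{-1/2}1_{\{|\theta|<|c|\tau/2\}}\quad\text{in }L^2(\T).
$$
\end{lemma}

\begin{proof}
Consider the frequencies in the indicated interval whose relative distance from its ends is bounded below. In (ii) replace the sum by an integral, using (E1). Complete the square and use $|\int_\R e(y^2/2)\,dy|=1$. This gives the asserted modulus up to a factor $1+o(1)$. These frequencies account for almost all of the squared norm, which is known from Parseval's identity. So the others are negligible.
\end{proof}

A \emph{model} consists of
\begin{itemize}
\item a map $F:\T^d\to A$, $d\ge2$, which is locally constant outside a closed null set;
\item a continuous probability density $\rho$ on $\T^d$;
\item a finite set $M=-M$ of primitive vectors in $\Z^d$, and vectors $a_k\in\C^A$, $k\in M$, with $a_{-k}=\overline{a_k}$;
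\item a number $\kappa>0$ and a vector $v\in\Z^d$ such that $\lambda_k:=|k\cdot v|>0$ for all $k\in M$.
\end{itemize}
Its \emph{error} is
$$
\int_{\T^d}\Big|f(F(x))-\sum_{k\in M}\sqrt{\kappa\lambda_k}\,a_ke(k\cdot x)\Big|^2dx.
$$
The model is \emph{$(\ell,\delta)$-typical} if, for each $\alpha\in\operatorname{supp}\rho$ and uniformly distributed $x$, the law of $(F(x+t\alpha))_{0\le t<\ell}$ is at distance less than $\delta$ from the corresponding marginal of $\nu$. This law is continuous in $\alpha$, so the same holds in a neighborhood of $\operatorname{supp}\rho$. We write $\rho_k$ for the density of $k\cdot\alpha\in\T$ when $\alpha$ has density $\rho$. It is continuous.

A \emph{family} is a finite set of models with positive weights $\tau$ of sum $1$. Its error is the weighted mean of the errors. Its \emph{occupancy} of a set $\Delta\subset\C^A$ is the function
$$
\occ_\Delta(\theta)=\sum_{\text{models}}\tau\kappa\sum_{k\in M:\ a_k\in\Delta}\lambda_k\rho_k(\theta).
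$$
In Section~4 this will be the proportion of frequencies near $\theta$ at which a Fourier transform lies in $\Delta$.

\begin{lemma}\label{models}
Let $Z$ be admissible and $\eps>0$. There are $C>1$ and a finite Borel partition $\mathcal D$ of the shell $\mathcal S=\{1/C\le|z|\le C\}$ into sets of $\dist$-diameter less than $\eps$ such that $\int\E|Z|^21_{\{Z\notin\mathcal S\}}\,d\theta<\eps^2$ and the following holds. For all $\ell$ and $\delta>0$ there is a family of $(\ell,\delta)$-typical models, with error less than $2\eps^2$ and all $a_k\in\mathcal S$, such that
$$
\sum_{\Delta\in\mathcal D}\occ_\Delta\le1,\qquad \sum_{\Delta\in\mathcal D}\|\occ_\Delta-\varpi_\Delta\|_1<\delta,
$$
where $\varpi_\Delta(\theta)=\Prob(Z(\theta,\cdot)\in\Delta)$.
\end{lemma}

\begin{proof}
Choose $C$ and $\mathcal D$ satisfying the first requirements. We may assume that the sets $\Delta$ are invariant under multiplication by unimodular numbers, and that their boundaries are null for the law of $Z$ under $d\theta\times\Prob$.

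Put $\sinc\xi=\sin(\pi\xi)/(\pi\xi)$, so that $\sum_{n\in\Z}\sinc^2(\xi+n)=1$. Let $[z]$ be the class of $z$ in the projective space. Let $\Theta$ be the image of the measure $\sinc^2\xi\,|Z(\xi,\omega)|^2\,d\xi\,d\Prob$ on $\R\times\Omega$ under $(\xi,\omega)\mapsto(\xi,[Z],|Z|)$. Its total mass is $\int|f|^2d\nu$.

\emph{Step 1: directions.} Take independent words $w_y$, $y\in\{0,1,2\}^D$, of length $q$ and law $\nu$. On $\T^{1+D}=[0,1)^{1+D}$ put
$$
F(x_0,\dots,x_D)=w_{(\lfloor3x_1\rfloor,\dots,\lfloor3x_D\rfloor)}(\lfloor qx_0\rfloor).
$$
Up to a unimodular factor, the Fourier coefficient $c_k$ of $f\circ F$ at $k=(k_0,k')$ is
$$
\frac{\sinc(k_0/q)}{\sqrt q}\cdot\prod_{i=1}^D\frac{\sinc(k_i/3)}{\sqrt3}\cdot3^{-D/2}\sum_ye(-k'\cdot y/3)\,\widehat{w_y}(k_0/q).
$$
We consider only those $k$ for which some coordinate of $k'$ is $\pm1$. They are primitive. The squares of the middle factor form a product probability on $\Z^D$, and these $k'$ have probability tending to $1$ as $D\to\infty$.

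For such $k$ the law of the last factor does not depend on $k'$, and its fourth moment is bounded in $D$. By the central limit theorem it tends to a Gaussian law with covariance $\E\widehat{w_y}\widehat{w_y}^*(k_0/q)$, which is a Fej\'er mean of $\Phi$. The limit is circularly symmetric because $\sum_ye(-2k'\cdot y/3)=0$.

Let $q\to\infty$, with $D$ growing sufficiently fast. By \eqref{adm}, the measures
$$
\E\sum_k|c_k|^2\delta_{(k_0/q,\,[c_k])}
$$
converge weakly to the projection of $\Theta$ on the first two coordinates, with convergence of total masses. With probability tending to $1$, the empirical law of the words $w_y$ is within $1/q$ of $\nu$. We condition on this event. The limit is unchanged, since $\sum|c_k|^2\le2$. For $\alpha=(\vartheta/q,0,\dots,0)$ with $|\vartheta-1|\le\eta$, the law of $(F(x+t\alpha))_{t<\ell}$ is now within
\begin{equation}\label{typ}
O(\ell\eta+\ell/q)
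\end{equation}
of $\nu$. Indeed, outside a set of $x_0$ of this measure, $\lfloor qx_0+t\vartheta\rfloor=\lfloor qx_0\rfloor+t<q$ for all $t<\ell$.

\emph{Step 2: lengths.} After normalization, couple the above measures with their limit so that the distance between the coupled points tends to $0$ in probability. Draw a third coordinate from the conditional law of $\Theta$ given the limit point. This defines a Markov kernel which assigns a random length to each pair $(k_0/q,[c_k])$. For $k_0>0$ and $c_k\ne0$ let $a_k$ be the positive multiple of $c_k$ with this length, and put $a_{-k}=\overline{a_k}$. Then
$$
\E\sum_k|c_k|^2\delta_{(k_0/q,\,[a_k],\,|a_k|)}\to\Theta.
$$

Let $M$ consist of those $k$ for which $1/C'\le|k_0|/q\le C'$, $a_k\in\mathcal S$, and $|k|$ is below a large cutoff depending on $q$ and $D$. If $C'$ and then $q$ are large, $\E\sum_{k\notin M}|c_k|^2<\eps^2$. We round the lengths to a fine finite grid in $[1/C,C]$. There are now finitely many outcomes, and their probabilities will be the weights $\tau$. For $\Delta\in\mathcal D$,
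$$
\E\sum_{k\in M,\ a_k\in\Delta}\frac{|c_k|^2}{|a_k|^2}\,\delta_{k_0/q}\to1_{\{1/C'\le|\xi|\le C'\}}\sinc^2\xi\ \varpi_\Delta(\xi)\,d\xi
$$
weakly.

Let $\vartheta$ have a continuous density supported in $[1-\eta,1+\eta]$, and let $\rho^\xi$ be the density of $\xi\vartheta$ modulo $1$. It is jointly continuous in $\theta$ and $\xi\ne0$. Hence
\begin{equation}\label{occ}
\E\sum_{k\in M,\ a_k\in\Delta}\frac{|c_k|^2}{|a_k|^2}\,\rho^{k_0/q}\to\int_{1/C'\le|\xi|\le C'}\sinc^2\xi\ \varpi_\Delta(\xi)\rho^\xi\,d\xi
\end{equation}
uniformly on $\T$. For $C'$ large and then $\eta$ small, the right-hand side is as close to $\varpi_\Delta$ in $L^1$ as we wish. Since $\sum\varpi_\Delta\le1$, its sum over $\Delta$ is everywhere at most $1+o(1)$ as $\eta\to0$. We fix $C'$, $\eta$, $q$ in this order, making \eqref{typ} less than $\delta$ as well.

\emph{Step 3: splitting the coefficients.} Fix an outcome. Choose an integer vector $v$ with $\lambda_k=|k\cdot v|>0$ on $M$, and put $n_k=|c_k|^2/(\lambda_k|a_k|^2)$. The vectors of $M^+=\{k\in M:k_0>0\}$ are pairwise non-parallel. For $l\in M^+$ take a real vector $b_l^0$ orthogonal to $l$ and to no other element of $M^+$. Put $b_l=b_l^0+\zeta\gamma_ll/|l|^2$. For suitable constants $\gamma_l>0$ and $\zeta\to0$,
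$$
\prod_{l\in M^+}|k\cdot b_l|=(1+O(\zeta))\,\zeta\gamma_k\prod_{l\ne k}|k\cdot b_l^0|=(1+O(\zeta))\,\zeta n_k,\qquad k\in M^+.
$$
Put $g(y)=t\sum_lb_ly_l^2/2$ for $y\in[0,1)^{M^+}$, where $\zeta$ is small and then $t$ is large. Let $1/\kappa=\zeta t^{\#M^+}$. By Lemma~\ref{chirp}(i), $e(k\cdot g(y))$ is arbitrarily close in $L^2$ to a trigonometric polynomial with $(1+o(1))n_k/\kappa$ coefficients, all of modulus $\sqrt{\kappa/n_k}$. For $-k$ we take the conjugate polynomial.

Replace $F$ by $F(x+g(y))$ and $v$ by $(v,0)$. Replace each $k\in M$ by the primitive vectors $(k,k'')$, where $k''$ runs over the frequencies of its polynomial. Since $c_k\sqrt{\kappa/n_k}=\sqrt{\kappa\lambda_k}\,a_k$, we take for $a_{(k,k'')}$ the appropriate unimodular multiple of $a_k$. The error is then arbitrarily close to $\sum_{k\notin M}|c_k|^2$. The sum of $\kappa\lambda_k$ over the descendants of $k$ is arbitrarily close to $|c_k|^2/|a_k|^2$.

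Let $\rho$ be the product of the density of $\vartheta/q$ in the first coordinate and a narrow bump at $0$ in the others. If the bump is narrow enough, the model is $(\ell,\delta)$-typical, and $\rho_{(k,k'')}$ is uniformly close to $\rho^{k_0/q}$. So $\occ_\Delta$ is uniformly close to the left-hand side of \eqref{occ}. Finally, multiply every $\kappa$ by a factor slightly less than $1$ to get $\sum\occ_\Delta\le1$.
\end{proof}

\section{Words with prescribed Fourier transforms}

Our purpose in this section is to prove the following statement.

\begin{proposition}\label{words}
Let $\chi$ be a coloring, let $Z_1,\dots,Z_{r'}$ be admissible maps on $\T\times\Omega$, and let $0<\eps<1$. Let $\Psi\ge0$ be an integrable function on $\T\times\Omega$, even in $\theta$. There is an even measurable map $\omega:\T\to\Omega$ such that the functions $z_j(\theta)=Z_j(\theta,\omega(\theta))$ are in $L^2$,
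\begin{equation}\label{Psi}
\int\Psi(\theta,\omega(\theta))\,d\theta<\int\E\Psi\,d\theta+\eps,
\end{equation}
and the following holds for all large $N$. There are legal words $w_1,\dots,w_{r'}$ of length $N$, an integer $L\ge1/\eps$, and a partition of each word into intervals, called \emph{segments}, of length between $L/\eps^2$ and $\eps N$, such that for each $j$:
\begin{enumerate}
\item[(a)] $\|\dist(\widehat{w_j},z_j)\|_2<\eps$.
\item[(b)] $|\int(\widehat{w_j}\widehat{w_j}^*-\Phi)e(t\theta)\,d\theta|<\eps$ for all $t\in\Z$.
\item[(c)] The empirical law of the subwords of $w_j$ of length $\lceil1/\eps\rceil$ is within $\eps$ of $\nu$.
\item[(d)] Take any $l$ subwords of length $L$ lying in $l$ distinct segments of $w_1,\dots,w_{r'}$, and read them in parallel. The empirical law of the $l$-tuple of letters is within $l\eps$ of the product of the one-letter marginals of $\nu$.
\item[(e)] Let $u$ be a word of $\ell\le L/\eps$ colors. Any disjoint subwords of $w_j$ resembling $u$ have total length at most $(\ell\nu\langle u\rangle+\eps)N$.
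\end{enumerate}
\end{proposition}

We need two auxiliary statements.

\begin{lemma}[Kahn \cite{Ka}]\label{kahn}
For every $R\in\N$ and $\zeta>0$ there is $\zeta'>0$ with the following property. Let the edges of a finite $R$-uniform hypergraph carry non-negative weights. Suppose that the edges through any vertex have total weight at most $1$, and those through any two distinct vertices have total weight at most $\zeta'$. Then there is a set of pairwise disjoint edges whose cardinality is at least $1-\zeta$ times the sum of all weights.
\end{lemma}

\begin{lemma}\label{pattern}
Partition $(0,1/2)$ into intervals of length at most $\eta$. Let $\omega(\theta)$ be constant on each of them, with independent values of law $\Prob$. For every integrable $\Psi$ on $(0,1/2)\times\Omega$,
$$
\sup_{t\in\Z}\Big|\int_0^{1/2}\big(\Psi(\theta,\omega(\theta))-\E\Psi(\theta,\cdot)\big)e(t\theta)\,d\theta\Big|\to0
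$$
in probability as $\eta\to0$.
\end{lemma}

\begin{proof}
The expected supremum is at most $2\|\Psi\|_1$, so we may assume $\Psi$ bounded. The integral $X_t$ is then a sum of independent centered terms, each bounded by a constant times the length of its interval. Hence $\E|X_t|^4=O(\eta)\E|X_t|^2$. By Parseval's identity, $\E\sum_t|X_t|^4=O(\eta)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{words}]
Fix $\delta>0$, sufficiently small in terms of $\eps$, $\#A$ and $r'$. The remaining choices are made in this order: the models; a small $\zeta$ and a large $\Lambda$; a large prime $P$; vectors $v_S$; the length $N$. The construction is carried out for every $j$ with the same $\omega$, and we omit the index $j$.

\emph{Step 1: models on separated scales.} Apply Lemma~\ref{models} to $Z$, with $\delta$ in place of $\eps$. Put $n=\ell_0=\lceil1/\delta\rceil$. For $i=1,\dots,n$ in turn, choose:
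\begin{itemize}
\item a family $\mathcal F_i$ of $(\ell_{i-1}+2h,\delta/\ell_{i-1})$-typical models as in that lemma, with $\sum_\Delta\|\occ_\Delta-\varpi_\Delta\|_1<\delta^2/C^2$;
\item $\varrho_i>0$ such that $\varrho_i\max_{\mathcal F_i}\#M<(\delta/n)\min_{\mathcal F_i}\kappa$;
\item $\ell_i>\ell_{i-1}$ such that $\big(\sum_k\sqrt{\kappa\lambda_k}\,|a_k|\big)^2<\delta\varrho_i\ell_i$ for every model of $\mathcal F_i$.
\end{itemize}
Merge these families, dividing all weights by $n$. The bounds on error and occupancy are preserved.

\emph{Step 2: marking the frequencies.} Let $\Lambda$ be a large common multiple of all $\lambda_k$. The intervals $[c\Lambda/P,(c+1)\Lambda/P)$, $c\in\N$, contained in $(0,1/2)$ are called \emph{cells}. Give $\omega$ independent values of law $\Prob$ on the cells and on the two leftover intervals, and extend it evenly.

Each cell $I$ also receives a random \emph{mark}. This is either void, or consists of a model, a vector $k$ of this model and a residue modulo $\lambda_k$. A given model and $k$ occur with probability equal to the mean of $\tau\kappa\lambda_k\rho_k$ over $I$, and the residue is uniform. This is possible because $\sum\occ_\Delta\le1$. Put $a(\theta)=a_k$ on a cell with such a mark, and $a(\theta)=0$ elsewhere in $(0,1/2)$.

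We couple the mark with the value $\omega_I$ of $\omega$ on $I$, independently for different cells. Let $\theta_I$ be uniform in $I$. By maximal coupling, $a|_I$ and $Z(\theta_I,\omega_I)$ lie in the same $\Delta$, or both outside $\mathcal S$, except with probability at most the mean of $\sum_\Delta|\occ_\Delta-\varpi_\Delta|$ over $I$. Replacing $\theta_I$ by $\theta\in I$ changes the integral of this probability by $o(1)$ as $P\to\infty$, since translations are continuous in $L^1$. Therefore
$$
\E\int_0^{1/2}\dist(z,a)^2\,d\theta=O(\delta^2)+o(1),
$$
with an absolute constant. We use Markov's inequality, and apply Lemma~\ref{pattern} to $\Psi$ and to the entries of $ZZ^*$. For large $P$, with probability at least $1/2$, we have \eqref{Psi} and, for every $j$,
\begin{equation}\label{za}
\int_0^{1/2}\dist(z,a)^2\,d\theta<\delta,\qquad\sup_t\Big|\int_\T(zz^*-\Phi)e(t\theta)\,d\theta\Big|<\delta.
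\end{equation}

\emph{Step 3: a matching.} Fix a model with $M\ne\emptyset$. In this step the implied constants may depend on everything chosen before $P$. Consider pairs $\mathsf v=(t/P,k)$, where $t\in\Z$, $k\in M$ and $t/P$ lies in a cell. Call $\mathsf v$ a \emph{vertex} if this cell is marked by our model, $k$ and the residue of $t$. This has probability $\pi(\mathsf v)=\tau\kappa\rho_k(t/P)+o(1)$. With probability tending to $1$ there are $(1+o(1))\tau\kappa P\,\#M/2$ vertices.

For $\alpha\in(P^{-1}\Z/\Z)^d$ put
$$
\mathsf e(\alpha)=\{(k\cdot\alpha,k):k\in M,\ k\cdot\alpha\in(0,1/2)\}.
$$
For all but $O(P^{d-1})$ values of $\alpha$, this set consists of $\#M/2$ pairs lying in distinct cells. We ignore the other values. If all these pairs are vertices and $\rho(\alpha)>\zeta$, we make $\mathsf e(\alpha)$ an edge of weight
$$
\mathsf w(\alpha)=\frac{\tau\kappa P^{1-d}(\rho(\alpha)-\zeta)}{\prod_{\mathsf v\in\mathsf e(\alpha)}\pi(\mathsf v)}.
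$$
Otherwise $\mathsf w(\alpha)=0$. Weights of coinciding edges are added. The functions $\rho_k(k\cdot\alpha)$ are bounded away from $0$ on $\{\rho\ge\zeta\}$, so $\mathsf w(\alpha)=O(P^{1-d})$.

Two weights are independent unless the corresponding sets use a common cell. Hence the total weight has variance $O(P^d\cdot P^{d-1}\cdot P^{2-2d})=O(P)$. Its mean is at least $(1-\zeta-o(1))\tau\kappa P$.

Condition on $\mathsf v=(t/P,k)$ being a vertex, and call the total weight of the edges through $\mathsf v$ its load. The load is always $O(1)$, and it vanishes unless $\pi(\mathsf v)$ exceeds a positive constant. Since $k$ is primitive, a change of coordinates in $GL_d(\Z)$ and Riemann sums give
$$
P^{1-d}\sum_{k\cdot\alpha=t/P}\rho(\alpha)=\rho_k(t/P)+o(1)
$$
uniformly in $t$. So the mean load is at most $1+o(1)$. Any $k'\in M\setminus\{\pm k\}$ is linearly independent of $k$ modulo $P$. Hence only $O(P^{d-2})$ of the $P^{d-1}$ values of $\alpha$ with $k\cdot\alpha=t/P$ use any other given cell. It follows that the load has variance $O(1/P)$, and that the weight through any two vertices is $O(1/P)$.

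By Chebyshev's inequality, the expected number of vertices with load greater than $1+\zeta$ is $O(1)$. Delete the edges through them, divide the weights by $1+\zeta$, and apply Lemma~\ref{kahn}. With probability tending to $1$, we obtain
$$
H=\lfloor(1-4\zeta)\tau\kappa P\rfloor
$$
points $\alpha\in\operatorname{supp}\rho$ with pairwise disjoint edges. These edges cover all but a proportion $5\zeta$ of the vertices. For a model with $M=\emptyset$ take any $H$ points of $\operatorname{supp}\rho$. We fix an outcome for which this construction succeeds for all models, and \eqref{Psi} and \eqref{za} hold.

\emph{Step 4: the words.} Divide $[0,N)$ into segments, giving each model $H$ segments of length $\tau N/H+O(1)$. Assign to these segments $S$ the $H$ points $\alpha_S$ found above. We call $k\cdot\alpha_S$, $k\in M$, the \emph{frequencies} of $S$. Distinct segments of one word have no common frequency.

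Choose $v_S\in\R^d$ very close to $Hv/(\tau P)$ and independent of $N$. We do this so that the coordinates of all $v_S$, over all $r'$ words, are linearly independent over $\mathbb Q$. Let $t_S$ be the center of $S$. For $t\in S$ put
$$
x_S(t)=t\alpha_S+\frac{(t-t_S)^2}{2N}\,v_S,\qquad y(t)=\sum_{k\in M}\sqrt{\kappa\lambda_k}\,a_ke(k\cdot x_S(t)).
$$
The velocity $x_S'(t)$ stays within $O(1/P)$ of $\alpha_S$. Write the letter $F(x_S(t))$ at place $t$. Then replace by $*$ every letter which is not part of a complete block followed by $*$. The result is a legal word $w$. This repair depends only on letters within distance $h$, and it does not change sequences in the support of $\nu$.

Let $L$ be the integer part of $\delta^2$ times the least length of a segment in any of the words. The required bounds on lengths hold for large $P$ and $N$.

\emph{Step 5: proof of \textup{(c)} and \textup{(d)}.} Let $S_1,\dots,S_l$ be distinct segments. Any non-trivial integer combination $\sum_ik_i\cdot x_{S_i}(t+t_i)$ has second derivative $c/N$ with $c\ne0$. By (E3) and Weyl's criterion, the points $(x_{S_i}(t+t_i))_{i\le l}$, $0\le t<L$, become equidistributed in the product of the tori as $N\to\infty$, uniformly in the $t_i$. The same is true on intervals of any length proportional to $N$.

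For bounded $t'$ we have $x_S(t+t')=x_S(t)+t'x_S'(t)+O(1/N)$. So typicality gives the following.
\begin{itemize}
\item[($\star$)] Consider an interval of length at least $L$ inside a segment coming from $\mathcal F_i$. On it, the empirical law of the subwords of $w$ of any length $\ell\le\ell_{i-1}$ is within $\delta/\ell_{i-1}+o(1)$ of $\nu$, and the repair changes a proportion at most $\delta+o(1)$ of the letters.
\end{itemize}
This proves (c). Together with the joint equidistribution it proves (d). It also gives
\begin{equation}\label{wy}
\frac1N\sum_{t<N}|f(w(t))-y(t)|^2=O(\delta).
\end{equation}

\emph{Step 6: proof of \textup{(a)} and \textup{(b)}.} Put $\widehat y(\theta)=N^{-1/2}\sum_t y(t)e(-t\theta)$, and apply Lemma~\ref{chirp}(ii) to the contribution of each pair $(S,k)$. This contribution is a unimodular function times $(1+O(\zeta))a_k$ on the arc of length $\lambda_k/P$ centered at $k\cdot\alpha_S$, and is zero elsewhere. The $L^2$ error in this description is arbitrarily small if $v_S$ is close to $Hv/(\tau P)$ and $N$ is large.

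The arcs centered at all vertices of a marked cell tile a translate of this cell by at most $\lambda_k/P$. So no point is covered by more than two arcs. Outside a set of small measure, each point of a cell with a non-void mark is covered exactly once, by an arc with the $k$ of this mark, and the other points of $(0,1/2)$ are not covered. The exceptional set has measure $O(\zeta+1/\Lambda)$, with a constant depending only on the models. Thus $\int_0^{1/2}\dist(\widehat y,a)^2<\delta$ if $\zeta$ and $1/\Lambda$ are small.

By \eqref{za} and \eqref{wy} we get $\|\dist(\widehat w,z)\|_2=O(\sqrt\delta)$, which proves (a). Hence $\|\widehat w\widehat w^*-zz^*\|_1=O(\sqrt\delta)$, and (b) follows from \eqref{za}.

\emph{Step 7: proof of \textup{(e)}.} Here the implied constants depend only on $\#A$. Consider disjoint subwords resembling $u$. Those which are not inside a segment have total length at most $\delta N$. The segments of each $\mathcal F_i$ occupy $N/n+O(1)$ places.

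If $\ell\le\ell_{i-1}$, then by ($\star$) the subwords in the segments of $\mathcal F_i$ have total length at most $(\ell\nu\langle u\rangle+2\delta)N/n$. There is at most one $i$ with $\ell_{i-1}<\ell<\ell_i$, and it contributes $O(\delta N)$.

It remains to treat those $i$ for which $\ell\ge\ell_i$. Let $\Xi$ be the linear map on $\C^A$ which sums the coordinates over each fiber of $\chi$. Then
$$
|\Xi f|^2\le2,\qquad\langle\Xi f(a),\Xi f(a')\rangle\ge1_{\{\chi(a)=\chi(a')\}}-1/5.
$$
Discard the subwords on which the mean of $|\Xi(f(w(t))-y(t))|^2$ exceeds $10^{-3}$. By \eqref{wy}, their total length is $O(\delta N)$. Any two remaining subwords agree in color in at least $\ell/2$ places. So the mean inner product of the two corresponding pieces of $\Xi y$ exceeds $1/5$.

Suppose they lie in segments $S,S'$ of $\mathcal F_i$. If every frequency of $S$ were at distance more than $\varrho_i$ from every frequency of $S'$, then (E2) and the choice of $\ell_i$ would bound this mean by $O(\delta)$. So some frequency of $S'$ is within $\varrho_i$ of a frequency of $S$. For fixed $S$ there are at most $(2\varrho_iP+1)\max_{\mathcal F_i}\#M$ such segments $S'$, and each has length at most $2N/(P\min_{\mathcal F_i}\kappa)$. Their total length is $O(\delta N/n)$. Summing over $i$ proves (e).
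\end{proof}

\section{Mixing transformations with a given multiplicity function}

Let $w_1,\dots,w_{r'}$ be words as in Proposition~\ref{words}, and let $p'$ be a probability vector with $r'$ positive entries. Denote by $\nu'$ the block chain with parameters $(p',N,\sqrt\eps N)$ and by $A'$ its alphabet. Define $\pi:A'\to A$ by $\pi(j,t)=w_j(t)$ and $\pi(*)=*$, and apply it to sequences letter by letter. The measure $\pi\nu'$ is carried by the support of $\nu$. By (c), it tends weakly to $\nu$ as $\eps\to0$.

\begin{proposition}\label{step}
Let $\nu$ be a block chain with $r$ blocks, a coloring $\chi$ and a white generator $\phi$. Let $m:\T\to\{1,\dots,k\}$ be even and measurable, where $k\le r$ and $k\max_jp'_j\le1$. Write $g(\phi)=(1_{\{m\ge i\}}(U)\phi_i)_{i\le k}$. Let $Q$ be a matrix of trigonometric polynomials with $\|Q(U)f-g(\phi)\|_{L^2(\nu)}<\delta$, and let $\delta'>0$.

For every sufficiently small $\eps$ there are words and segments as in Proposition~\ref{words}, satisfying \textup{(b)--(e)}, and a white generator $\phi'$ of $\nu'$ such that:
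\begin{enumerate}
\item[(i)] $\|Q(U)(f\circ\pi)-g(\phi')\|_{L^2(\nu')}<\delta$;
\item[(ii)] $\|f\circ\pi-R(U)g(\phi')\|_{L^2(\nu')}<\delta'$ for some matrix $R$ of trigonometric polynomials;
\item[(iii)] at every lag, the covariance matrix of $f\circ\pi$ under $\nu'$ is within $\delta'$ of that of $f$ under $\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Horn's theorem \cite{Ho}, any numbers in $[0,1]$ with integer sum $m$ form the diagonal of an orthogonal projection of rank $m$. So for each $m\le k$ there is an $m\times r'$ matrix $V_m$ with orthonormal rows whose $j$-th column has squared norm $mp'_j$.

Let $\Omega$ carry, for each $m\le k$, the following independent objects: a Haar distributed unitary $m\times m$ matrix $O_m$; an $(r-m)\times m$ matrix $\Gamma_m$ of independent standard complex Gaussians; a variable $G_m$ with density $x^me^{-x}/m!$ on $(0,\infty)$. For $0<\theta<1/2$ and $m=m(\theta)$ define the $r\times r'$ matrix
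$$
Y(\theta,\cdot)=\begin{pmatrix}I_m\\ G_m^{-1/2}\Gamma_m\end{pmatrix}O_mV_m.
$$
Its first $m$ rows are orthonormal, and the other rows are their linear combinations.

Write the $j$-th column as $\sqrt{p'_j}\,Y_j$. Then $Y_j$ has the law of $\sqrt m\,(\xi,G_m^{-1/2}\gamma')$, where $\xi$ is uniform on the unit sphere of $\C^m$, $\gamma'$ is standard Gaussian in $\C^{r-m}$, and $\xi,\gamma',G_m$ are independent. A standard Gaussian vector in $\C^r$ has the form $\gamma=(G^{1/2}\xi,\gamma')$, where $G$ has density $x^{m-1}e^{-x}/(m-1)!$. So for $\varphi$ homogeneous as in \eqref{adm},
$$
\E\varphi(\gamma)=\E\,G\varphi(\xi,G^{-1/2}\gamma')=m\,\E\varphi(\xi,G_m^{-1/2}\gamma')=\E\varphi(Y_j).
$$
Write $f=K(U)\phi$. It follows that the maps $Z_j=KY_j$ are admissible and that $\E YY^*=I$.

Let $D(\theta)$ be the $k\times r$ matrix with $D_{ii}=1_{\{m\ge i\}}$ and zeros elsewhere, so that $g(\phi)=D(U)\phi$. Put $\Psi=|(QK-D)Y|^2$. Then $\int\E\Psi=\|QK-D\|_2^2<\delta^2$. Apply Proposition~\ref{words} to these data. Below, $o(1)$ refers to $\eps\to0$, with $N$ large depending on $\eps$.

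Let $W$ be the matrix with columns $\sqrt{p'_j}\,\widehat{w_j}$. By (a), $\|W-K\widetilde Y\|_2<\eps$, where $\widetilde Y(\theta)$ is $Y(\theta,\omega(\theta))$ with its columns multiplied by measurable unimodular factors. These factors affect neither $\Psi$ nor the stated properties of the rows.

Let $\sigma'$ and $\Sigma'$ be the objects of Section~2 for $\nu'$, and put $s'=\sqrt\eps N$. Since $1_{(j,t)}=U^{-t}1_{(j,0)}$,
$$
f\circ\pi-f(*)1_*=\Big(\frac N{N+s'}\Big)^{1/2}W(U)\sigma'+\text{const}.
$$
Both $\|f(*)1_*\|$ and the constant are $o(1)$, the latter by (c). The left-hand side has squared norm $\frac N{N+s'}\|W\|_2^2$. Hence $\|W\Sigma'^{1/2}\|_2\le\|W\|_2$, and
$$
\|W\Sigma'^{1/2}-W\|_2^2\le2\int\big(|W|^2-\tr(W\Sigma'^{1/2}W^*)\big)\,d\theta.
$$
The trace is non-negative. By (a), the integral of $|W|^2$ over a small neighborhood of $0$, independent of $N$, is $O(\eps^2)$. Outside this neighborhood $\Sigma'\to I$ uniformly as $N\to\infty$, by \eqref{Sigma}. So the right-hand side is at most $o(1)$. With $\phi^0=\Sigma'^{-1/2}(U)\sigma'$ we obtain
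\begin{equation}\label{fpi}
f\circ\pi=W(U)\phi^0+o(1)=(K\widetilde Y)(U)\phi^0+o(1)\quad\text{in }L^2(\nu').
\end{equation}
The first equality and (b) give (iii).

Complete the first $m(\theta)$ rows of $\widetilde Y(\theta)$ measurably to a unitary matrix $V(\theta)$, and put $\phi'=V(U)\phi^0$. This is a white generator, and $g(\phi')=(D\widetilde Y)(U)\phi^0$. By \eqref{fpi} and \eqref{Psi}, the norm in (i) is at most
$$
\|(QK-D)\widetilde Y\|_2+o(1)\le\|QK-D\|_2+o(1),
$$
which is less than $\delta$ for small $\eps$.

Finally, $(K\widetilde Y)(U)\phi^0=(K\widetilde YV^*)(U)\phi'$, and only the first $m(\theta)$ columns of $\widetilde YV^*$ can be non-zero. So the components of this vector lie in the closed invariant subspace generated by $g(\phi')$. This gives (ii).
\end{proof}

From now on $(E,r,b)$ satisfies (ii) of Main Theorem, and $m$ is an even measurable function on $\T$ with essential range $E$. Define probability vectors $p^{(n)}$ as follows.
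\begin{itemize}
\item If $r<\infty$, then $p^{(n)}$ consists of $b$ and $r-1$ equal entries.
\item If $r=\infty$ and $b>0$, it consists of $b$ and $n+\lceil1/b\rceil$ equal entries.
\item If $b=0$, it consists of $n$ equal entries.
\end{itemize}
All entries are positive, and the first one is the largest and tends to $b$. The numbers $k_n=\min(n,\sup E)$ are non-decreasing and satisfy $k_n\max_ip_i^{(n)}\le1$.

We construct block chains $\nu_n$ with parameters $(p^{(n)},h_n,s_n)$, alphabets $A_n$ and functions $f_n$, together with maps $\pi:A_{n+1}\to A_n$. We use these maps to lift functions to later stages. The composite map $A_n\to A_1$ serves as the coloring $\chi$. At stage $n$ we also choose:
\begin{itemize}
\item a white generator $\phi^{(n)}$, and we put $g^{(n)}=(1_{\{m\ge i\}}(U)\phi_i^{(n)})_{i\le k_n}$;
\item a function $\tilde g^{(n)}=Q_n(U)f_n$ of finitely many coordinates with $\|\tilde g^{(n)}-g^{(n)}\|_{L^2(\nu_n)}<2^{-n}$;
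\item an integer $\ell_n^*\ge h_n$, increasing with $n$, such that $\ell\nu_n\langle u\rangle<2^{-n}$ whenever $|u|=\ell\ge\ell_n^*$ (see \eqref{ball});
\item a closed weak neighborhood $\mathcal V_n$ of $\nu_n$ in the space of invariant probability measures on the support of $\nu_n$.
\end{itemize}
We take $\mathcal V_n$ so small that every $\lambda\in\mathcal V_n$ has these properties:
\begin{itemize}
\item[(V1)] the fibers of $\chi$ have $\lambda$-measure less than $1/10$;
\item[(V2)] $|\lambda(C)-\nu_n(C)|\le2^{-n}\nu_n(C)$ for all cylinders $C$ of length at most $4\ell_n^*$;
\item[(V3)] for $|t|\le n$, the integrals of $(U^t\tilde g^{(n)})\tilde g^{(n)*}$ with respect to $\lambda$ and $\nu_n$ differ by less than $2^{-n}$.
\end{itemize}

Start with $h_1=100$ and $s_1=2$. Given stage $n$, apply Proposition~\ref{step} to $\min(m,k_n)$, $p'=p^{(n+1)}$, $Q=Q_n$, $\delta=2^{-n}$ and $\delta'=2^{-n}/\#A_n$. Take $\eps=\eps_{n+1}<\delta'$ so small that $\nu_{n+1}:=\nu'$ projects into the interior of $\mathcal V_n$. Put $\phi^{(n+1)}=\phi'$ and $L_{n+1}=L$. Then choose $\tilde g^{(n+1)}$ so close to $g^{(n+1)}$ that, for some polynomial matrix $R_n$,
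\begin{equation}\label{cauchy}
\|\tilde g_i^{(n)}-\tilde g_i^{(n+1)}\|<2^{-n}\quad(i\le k_n),\qquad\|f_n-R_n(U)\tilde g^{(n+1)}\|<2^{-n}/\#A_n
\end{equation}
in $L^2(\nu_{n+1})$. These inequalities involve finitely many coordinates. So we can choose $\mathcal V_{n+1}$ such that they hold for all its elements and $\pi\mathcal V_{n+1}\subset\mathcal V_n$.

Let $X$ be the inverse limit of the supports of the $\nu_n$, with points $x=(x^{(n)})_{n\ge1}$, and let $T$ be the shift. By compactness there is a $T$-invariant probability $\mu$ whose $n$-th projection lies in $\mathcal V_n$ for every $n$. By (V2), $\nu_n\to\mu$ on every fixed cylinder.

The sets $\{x_0^{(n)}=(i,t)\}$, $0\le t<h_n$, are the levels of a tower $X_{n,i}$, which we call an \emph{$n$-tower}. By (V2), for $n\ge2$,
\begin{equation}\label{meas}
\mu(X_{n,i})=(1+o(1))p_i^{(n)}\ \text{ uniformly in }i,\qquad\mu(x_0^{(n)}=*)\le2\sqrt{\eps_n}.
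\end{equation}
Note that $\sum\sqrt{\eps_n}<\infty$ and $h_n\to\infty$; in particular $\mu$ is non-atomic. The partitions defined by $x_0^{(n)}$ increase. They generate, because for $n'\ge n$ the letter $x_0^{(n')}$ determines $x_t^{(n)}$ unless it is a spacer or lies within $|t|$ places of an end of its block. Hence every sequence $(X_{n,i_n})_n$ is fine.

\begin{theorem}\label{spectrum}
The maximal spectral type of $T$ is Lebesgue, and its multiplicity function is $m$. In particular, $T$ is mixing and $\M(T)=E$.
\end{theorem}

\begin{proof}
By \eqref{cauchy}, for each integer $i\le\sup E$ the functions $\tilde g_i^{(n)}$ converge in $L^2(\mu)$ to some $g_i$. By (V3),
$$
\langle U_T^tg_i,g_j\rangle=\delta_{ij}\int_{\{m\ge i\}}e(t\theta)\,d\theta.
$$
So the $g_i$ have mean zero and generate orthogonal cyclic spaces of spectral types $1_{\{m\ge i\}}\,d\theta$. Let $\mathcal H$ be the sum of these spaces and the constants. It remains to show that $\mathcal H=L^2(\mu)$.

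For this we must replace $\tilde g^{(n+1)}$ in the second inequality of \eqref{cauchy} by its limit. We therefore use the following freedom in the construction. The matrix $R_n$ is fixed before $\tilde g^{(n+1)}$ is chosen. Hence, at every stage $n'>n$, the bound $2^{-n'}$ for $\|\tilde g^{(n')}-g^{(n')}\|$ and the value $\delta=2^{-n'}$ can be replaced by a smaller number $\delta_{n'}$. The first inequality of \eqref{cauchy} at stage $n'$ then holds with $\delta_{n'}$. We agree that this has been done, with
$$
\delta_{n'}\sqrt{k_{n+1}}\,\|R_n\|_\infty\,\#A_n\le2^{-n'}\quad\text{for all }n<n'.
$$
Then
$$
\|f_n-R_n(U_T)(g_i)_{i\le k_{n+1}}\|_{L^2(\mu)}\le2^{1-n}/\#A_n.
$$
Let $a$ be a function of $x_0^{(n_0)}$ with $|a|\le1$. For each $n\ge n_0$ it is a constant plus a combination of the components of $f_n$ with coefficients bounded by $1$. So its distance from $\mathcal H$ is at most $2^{1-n}$, and thus $a\in\mathcal H$. Such functions span a dense subspace. Mixing follows from the Riemann--Lebesgue lemma.
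\end{proof}

\section{Self-joinings, rank and covering number of the limit transformation}

Each $n$-tower, $n\ge2$, corresponds to one of the words used to define $\nu_n$. The union of the levels which correspond to one segment of this word is called an \emph{$n$-segment}. It has measure at most $\eps_n$. Let $D_n$ be the set of points which lie outside the $n$-towers or within $L_n$ levels of an end of their $n$-segment. Then $\mu(D_n)=O(\sqrt{\eps_n})$, which is summable. A \emph{test function} is a real function of $x_0^{(n_0)}$ for some $n_0$.

\begin{theorem}\label{msj}
$T$ has minimal self-joinings of all orders and is mixing of all orders.
\end{theorem}

\begin{proof}
Let $a_1,\dots,a_l$ be test functions. If $x_1,\dots,x_l\notin D_n$ lie in distinct $n$-segments, then (d) gives
\begin{equation}\label{indep}
\frac1{L_n}\sum_{t<L_n}\prod_ia_i(T^tx_i)=\prod_i\int a_i\,d\mu+o(1).
\end{equation}
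Under a pairwise independent joining, two given coordinates lie in the same $n$-segment with probability at most $\eps_n$. By the Borel--Cantelli lemma, \eqref{indep} applies almost surely for all large $n$. Integrating it proves (J2).

Let $a,a'$ be test functions of mean zero. By Proposition~\ref{step}(iii) and the choice of $\delta'$, their covariances under $\nu_n$ and $\nu_{n+1}$ differ by $O(2^{-n})$ at every lag. So these covariances converge to $\langle U_T^ta,a'\rangle$ uniformly in $t$. By (b), for $x$ in the base of any $n$-tower and $|t|\le\eps_nh_n$,
\begin{equation}\label{auto}
\frac1{h_n}\sum_{0\le i<h_n}a(T^{i+t}x)a'(T^ix)=\langle U_T^ta,a'\rangle+o(1),
\end{equation}
uniformly in $x$ and $t$.

Let $\lambda$ be an ergodic 2-fold self-joining. Choose a pair $(x,y)$ which satisfies the ergodic theorem for $\lambda$, in both directions of time, for all products of test functions. We also require that $x,y\notin D_n$ for large $n$. If $x$ and $y$ lie in distinct $n$-segments for infinitely many $n$, then $\lambda=\mu\times\mu$ by \eqref{indep}.

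Otherwise, for all large $n$ they lie in the same $n$-tower, at levels whose difference $t_n$ satisfies $|t_n|\le\eps_nh_n$. Average over the time interval during which $y$ passes through this tower. This interval contains $0$ and has length $h_n$. So \eqref{auto} gives $\int a\otimes a'\,d\lambda=\lim\langle U_T^{t_n}a,a'\rangle$. If $(t_n)$ has a constant subsequence, $\lambda$ is an off-diagonal. If not, $\lambda=\mu\times\mu$ because $T$ is mixing. This proves (J1).
\end{proof}

To compute the rank and the covering number we show that the towers of the construction are essentially the only ones.

\begin{proposition}\label{towers}
Let $(Y_k)$ be a fine sequence of towers with $\inf\mu(Y_k)>0$. Along a subsequence, $\mu(Y_k\setminus X_{n_k,i_k})\to0$ for some $n_k\to\infty$ and some $i_k$.
\end{proposition}

\begin{proof}
We omit the index $k$ and pass to subsequences freely. Let $B$ and $\ell$ be the base and the height of $Y$. For $x\in B$, the \emph{column} of $x$ is $\{T^tx:0\le t<\ell\}$. By ``most'' we mean a proportion $1-o(1)$. Define $n$ by $\ell_{n-1}^*\le\ell<\ell_n^*$, so that $n\to\infty$. Write $h,s,L,\eps$ for $h_n,s_n,L_n,\eps_n$. Let $x,y$ be independent uniform points of $B$. Since the sequence is fine, the expected proportion of $t<\ell$ for which $T^tx$ and $T^ty$ have different colors tends to $0$.

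\emph{Short towers.} Suppose that $\ell\le L/\eps$. There is a word $u$ of $\ell$ colors which most columns resemble. By (e), such columns cover at most $(2^{1-n}+\eps)h+2\ell=o(h)$ places in each passage of an orbit through an $n$-tower. With \eqref{meas} this gives $\mu(Y)\to0$, a contradiction. Hence $\ell>L/\eps$.

\emph{Alignment.} Cut $[0,\ell)$ into pieces of length $L$, leaving a remainder of relative length less than $\eps$. Since $\mu(D_n)\to0$ and $\mu(Y)$ is bounded below, each of the orbits of $x$ and $y$ stays in a single $n$-segment on most pieces, in expectation. If these two segments are different, then by (d) and (V1) the colors agree in a proportion at most $1/10+2\eps$ of the piece. So the segments are the same on most pieces. We can therefore fix $y$ so that, for most $x\in B$, the set
$$
G(x)=\{0\le t<\ell:\ T^tx\text{ and }T^ty\text{ lie in the same $n$-segment}\}
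$$
has $(1-o(1))\ell$ elements.

Let $t_1<t_2<\cdots$ be the starting times of the blocks of $y^{(n)}$ which meet $[0,\ell)$. Let $J_1,J_2,\dots$ be their intersections with $[0,\ell)$. There are at most $\ell/h+2$ of them. If $\max_a|J_a|/\ell\to1$, then most of $Y$ lies in the $n$-tower of the longest $J_a$, and we are done. Suppose instead that $\max_a|J_a|/\ell$ is bounded away from $1$. We show that $\mu(Y)\to0$.

\emph{Several blocks.} Put $j=\max(2,\lceil\ell/(2h)\rceil)$. For most $x$, the set $G(x)$ meets at least $j$ of the intervals $J_a$. If it meets $J_a$, then a block of $x^{(n)}$ starts within $\eps h$ of $t_a$.

If $\ell\le\eps h$, one of these $t_a$ lies in $[0,\ell)$. The whole column of $x$ is then within $2\eps h$ steps of the base of an $n$-tower. Hence $\mu(Y)\le(4\eps h+1)/h+o(1)\to0$.

Let $\ell>\eps h$. For a set $\mathcal J$ of $j$ indices, let $B_{\mathcal J}$ be the set of $x\in B$ such that $G(x)$ meets $J_a$ for all $a\in\mathcal J$. The sets $T^iB_{\mathcal J}$, $0\le i<\eps h$, are disjoint. They are contained in the event that a block starts within $2\eps h$ of each $t_a$, $a\in\mathcal J$. Under $\nu_n$, a block starts at a given time with probability at most $1/h$, and with conditional probability at most $1/s$ given any past. Since $s=\sqrt\eps h$, this event has $\nu_n$-measure at most
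$$
(5\eps h)^jh^{-1}s^{1-j}=5\eps(5\sqrt\eps)^{j-1}.
$$
It depends on at most $4\ell_n^*$ consecutive coordinates. So (V2) gives $\mu(B_{\mathcal J})\le10h^{-1}(5\sqrt\eps)^{j-1}$. Now $\ell\le2jh$, and there are at most $4^{j+1}$ sets $\mathcal J$. Therefore
$$
\mu(Y)\le o(1)+320\,j\,(20\sqrt\eps)^{j-1}.
$$
This tends to $0$ uniformly in $j\ge2$, a contradiction.
\end{proof}

\begin{theorem}\label{rank}
$\beta(T)=b$ and $\rk T=r$.
\end{theorem}

\begin{proof}
The towers $X_{n,1}$ show that $\beta(T)\ge b$. Proposition~\ref{towers} and \eqref{meas} give $\beta(T)\le b$. The $n$-towers also show that $\rk T\le r$.

Suppose that $\rk T=k<r$. By Proposition~\ref{towers}, at most $k$ of the towers $X_{n,i}$, all with arbitrarily large $n$, cover an arbitrarily large part of $X$. They may belong to different stages $n_1<\dots<n_l$, where $l\le k$. Let $C_a$ be the union of the $n_a$-towers which are not among them.

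There is $c>0$ such that, for all large $n$, any $k$ entries of $p^{(n)}$ have sum at most $1-c$. So $\mu(C_l)\ge c/2$ when $n_1$ is large. By (c), the proportion of levels of any $(n_a+1)$-tower which lie in $C_a$ is at least $c-\sqrt{\eps_{n_a}}-\eps_{n_a+1}$. Also by (c), the proportion of levels of any $(n+1)$-tower which lie outside the $n$-towers is at most $\sqrt{\eps_n}+\eps_{n+1}$. These bounds are summable. Hence, for large $n_1$ and $a<l$, a proportion at least $c/2$ of the levels of every $n_{a+1}$-tower lies in $C_a$.

The set $C_{a+1}\cap\dots\cap C_l$ consists of complete passages through $n_{a+1}$-towers. By downward induction, $\mu(C_1\cap\dots\cap C_l)\ge(c/2)^k$. This set is disjoint from the chosen towers, a contradiction.
\end{proof}

Theorems~\ref{spectrum}, \ref{msj} and~\ref{rank} complete the proof of Main Theorem.

\section{Concluding remarks}

\begin{enumerate}
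\item The inequality $b\le1/\sup E$ is used only to apply Proposition~\ref{step}. There it is the condition for a projection of rank $m$ with diagonal $(mp_j)$ to exist. This explains why the classical bound on the multiplicity is the only restriction linking $E$ to the towers.
\item Mixing implies mixing of all orders for transformations of finite rank \cite{Ry1}, and in general according to the recent preprint \cite{OA3}. The proof above uses neither result.
\item All our realizations have Lebesgue maximal spectral type. We have not considered which singular spectral types are compatible with a given triple $(E,r,b)$.
\end{enumerate}

\end{document}
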